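\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\m}{{\mathbf m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dat}{\operatorname{dat}}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
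\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness of tangent maps in dimension three]{\L ojasiewicz inequalities and uniqueness of tangent maps for stationary harmonic maps in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stationary harmonic map from a domain in $\R^3$ to a closed real-analytic manifold has a unique tangent map and a unique defect measure at every point. This extends Simon's theorem to singularities at which energy concentrates, with no restriction on the bubble trees that form. The proof rests on a \L ojasiewicz inequality of Kurdyka type for the monotone density ratio, which also shows that the possible densities form a discrete set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main result}
Let $N$ be a closed Riemannian manifold and $\Omega\subset\R^3$ an open set. A map $u\in W^{1,2}_{loc}(\Omega,N)$ is \emph{stationary harmonic} if it is critical for the energy $E(u)=\frac12\int|du|^2$ under compactly supported variations of both the target and the domain. Its density ratio
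\[
\Theta(x,r)=\frac1{2r}\int_{B_r(x)}|du|^2
\]
is then nondecreasing in $r$. Consequently the rescalings $u_r(x)=u(x_0+rx)$ have conical subsequential limits as $r\to0$. By work of Lin \cite{Lin}, these take the form
\begin{equation}\label{limit}
u_r\rightharpoonup\phi\left(\frac{x}{|x|}\right),\qquad
\frac12|du_r|^2dx\rightharpoonup\frac12\left|d\,\phi\left(\frac{x}{|x|}\right)\right|^2dx+\sum_{i=1}^m\vartheta_i\,\mathcal H^1|_{\R_+p_i}.
\end{equation}
Here $\phi:S^2\to N$ is a harmonic map, the \emph{tangent map}. The last sum, with $p_i\in S^2$ and $\vartheta_i>0$, is the \emph{defect measure}.

The basic question about this procedure is whether the limit depends on the subsequence. White \cite{White} showed that tangent maps need not be unique when the target is merely smooth. For real-analytic $N$, Simon \cite{Simon} proved uniqueness when there is no defect measure, which includes the case of energy-minimizing maps. His argument applies the \L ojasiewicz--Simon inequality to the restrictions of $u$ to small spheres. When a defect measure is present, these restrictions bubble. They lie in no neighborhood of any fixed harmonic map, and the singularity is not known to be isolated.

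We shall prove that \emph{if $N$ is real-analytic, then both limits in \eqref{limit} exist as $r\to0$, at every point of every stationary harmonic map}.

\subsection{Related work}
The first \L ojasiewicz inequalities that allow bubbling are due to Topping \cite{Top97,Top04}, for maps $S^2\to S^2$. Waldron \cite{Wal1} removed Topping's hypotheses on the bubble tree at the cost of a weaker exponent, and used the result to prove continuity at finite-time singularities of harmonic map flow into $S^2$ \cite{Wal2}. For general analytic targets, Rupflin \cite{Rup} treated a single bubble on a constant map, following Malchiodi, Rupflin and Sharp \cite{MRS}. Rupflin, Waldron and Woodward \cite{RWW} recently applied such an estimate to flow singularities with one bubble. All of these results concern maps whose tension field is small in $L^2$. The spherical slices of a stationary map have no such bound.

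Our inequality can also be viewed as a quantitative form of energy quantization. Lin and Rivi\`ere \cite{LR} for spheres, and Naber and Valtorta \cite{NV} for general targets, proved that the densities $\vartheta_i$ are sums of energies of harmonic spheres. Uniqueness requires quantization with a rate, and we do not use their theorems. For stationary one-dimensional varifolds, which model the defect measure alone, uniqueness of tangent cones is due to Allard and Almgren \cite{AA}.

The finite-dimensional part of the proof concerns functions with the same kind of power-logarithmic expansions as the Dulac map of a resonant saddle. The use of the Phragm\'en--Lindel\"of principle for such functions is due to Ilyashenko \cite{Ily}. Kaiser, Rolin and Speissegger \cite{KRS} proved o-minimality in the non-resonant case, where logarithms are absent. We also use valuation-theoretic ideas from \cite{DD,DMM}, an argument of Lion \cite{Lion}, and theorems of Wilkie \cite{Wilkie} and Kurdyka \cite{Kur}.

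\subsection{\L ojasiewicz inequalities}
From now on, $N$ is a closed real-analytic Riemannian manifold. A \emph{Dini modulus} is a nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ with
\[
\int_0^1\frac{\omega(\delta)}{\delta^2}\,d\delta<\infty .
\]
The model is $\omega(\delta)=C\delta^\alpha$ with $\alpha>1$.

\begin{thm}\label{thm:loj}
Given $E_0>0$, there exist a finite set $\EE\subset\R$ and a Dini modulus $\omega$, depending only on $N$ and $E_0$, as follows. If $u:B_1\to N$ is stationary harmonic with
\[
\Theta(0,1)\le E_0,\qquad \Theta(0,1)-\Theta(0,e^{-8})\le\delta^2,
\]
then $\dist(\Theta(0,1),\EE)\le\omega(\delta)$.
\end{thm}

The proof passes through a version for maps concentrated near a line. Fix a smooth $\varphi\ge0$ that vanishes on $[1,\infty)$ and satisfies $\int_\R\varphi(t^2)\,dt=1$. Let $\ell$ be a line and $p\in\ell$. We call $(p,r,\ell)$ a \emph{$\delta$-tube} for $u$ if $u$ is stationary harmonic on $B_{10r}(p)$ and
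\[
r^{-3}\int_{B_{10r}(p)}\dist(x,\ell)^2|du|^2\le\delta^2.
\]
Its \emph{mass} is $\m(p,r)=\frac1{2r}\int\varphi(|x-p|^2/r^2)|du|^2$.

\begin{thm}\label{thm:tube}
Given $E_0>0$, there exist a finite set $\EE$ and a Dini modulus $\omega$, depending only on $N$ and $E_0$, such that every $\delta$-tube of mass $\m\le E_0$ satisfies $\dist(\m,\EE)\le\omega(\delta)$.
\end{thm}

\subsection{Applications to tangent maps}

\begin{thm}\label{thm:unique}
Let $u:\Omega\subset\R^3\to N$ be stationary harmonic and $x_0\in\Omega$.

\vspace{1mm}
\noindent (a) There exist $\phi$, $p_i$ and $\vartheta_i$ such that \eqref{limit} holds as $r\to0$, without passing to a subsequence. The maps $u_r$ converge in $L^2_{loc}(\R^3)$, and smoothly away from the origin and the rays $\R_+p_i$.

\vspace{1mm}
\noindent (b) If $B_R(x_0)\subset\Omega$ and $\Theta(x_0,R)\le E_0$, then
\[
\int_0^R\left\|\frac{d}{dr}u_r\right\|_{L^2(S^2)}dr\le C(N,E_0).
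\]
\end{thm}

In particular, the singular set can approach $x_0$ only tangentially to finitely many fixed rays.

\begin{cor}\label{cor:unique}
(a) The densities $\lim_{r\to0}\Theta(x,r)$ of all stationary harmonic maps from domains in $\R^3$ to $N$ form a closed discrete subset of $\R$.

\vspace{1mm}
\noindent (b) A stationary harmonic map $\R^3\to N$ with $\sup_r\Theta(0,r)<\infty$ has a unique tangent map and a unique defect measure at infinity.
\end{cor}

We do not show that $\omega$ can be taken to be a power, and we obtain no explicit rate of convergence.

\subsection{Idea of proof}
We restrict $u$ to a well-chosen sphere, decompose the restriction into a bubble tree, and cut every neck longer than $4\log(1/\delta)$.

The part above the cuts is compared with a finite-dimensional family of maps that are exactly harmonic on the necks. Their energy is not analytic at infinite neck length, but it has a Gevrey expansion in a complex sector (\S\ref{sec:neck}). We show that this suffices for a gradient inequality (\S\ref{sec:finite}). That inequality leaves no room for a logarithmic loss, whereas the slice has tension of order $\delta$ on each of about $\log(1/\delta)$ scales. An orthogonality argument in the radial variable shows that these contributions cancel on most slices (\S\ref{sec:tree}).

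Below each cut lies a $C\delta$-tube. We prove that a tube either splits into tubes of smaller mass, or becomes a $\delta/2$-tube at a smaller scale. The errors are then summable over arbitrarily many scales, and induction on the mass finishes the proof (\S\ref{sec:main}).

\section{Preliminaries}

\subsection{Conventions}
Dini moduli include $\delta^{3/2}$, and are closed under sums and under $\omega\mapsto C\omega(C\,\cdot)$. They can be enlarged freely away from zero, so Theorems \ref{thm:loj} and \ref{thm:tube} need only be proved for small $\delta$.

A map between real Banach spaces is \emph{analytic} if it is locally a norm-convergent power series. Such maps extend holomorphically to the complexifications and obey the implicit function theorem.

By Nash \cite{Nash}, we may assume that $N\subset\R^n$ is analytically and isometrically embedded. On a tubular neighborhood, average the Euclidean metric with its pullback under reflection across $N$. This gives an analytic metric for which $N$ is totally geodesic and has its original metric (cf.\ \cite{Hel}). We use it to define the energy of maps with values near $N$. The tension field is
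\[
\T(w)=\Delta w+\Gamma(w)(\nabla w,\nabla w),
\]
where $\Gamma(w)$ is a symmetric bilinear map depending analytically on $w$.

\begin{thm}[Bethuel \cite{Bet}]\label{thm:epsreg}
There exists $\eps_0(N)>0$ such that a stationary harmonic map with $\Theta(x,r)\le\eps_0$ is smooth on $B_{r/2}(x)$, where $r^j|d^ju|\le C_j\Theta(x,r)^{1/2}$ for $j\geq1$. The singular set of a stationary harmonic map on $\Omega\subset\R^3$ is closed and $\mathcal H^1$-null.
\end{thm}

\subsection{Slices}\label{ss:slices}
We treat the settings of Theorems \ref{thm:loj} and \ref{thm:tube} together.
\begin{itemize}
\item[(S)] The map $u$ is as in Theorem \ref{thm:loj}. Put $\Sigma=S^2$, $v(t,y)=u(e^{-4-t}y)$, $\kappa=1$ and $\m=\Theta(0,1)$.
\item[(T)] The triple $(0,1,\ell)$ is a $\delta$-tube of mass $\m\le E_0$, and $\ell$ is the $t$-axis in $\R^3=\{(t,y)\}$. Put $\Sigma=D_5\subset\R^2$, $v=u$ and $\kappa=0$.
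\end{itemize}
In both cases $|t|<4$, disks in $\Sigma$ are written $D_\rho(a)$, and $\nabla$ is the derivative along $\Sigma$. Where $v$ is smooth,
\begin{equation}\label{slicetension}
\T(v(t))=-v_{tt}+\kappa v_t-\Gamma(v)(v_t,v_t).
\end{equation}
For a compactly supported Lipschitz function $\chi$ on $\Sigma$, let
\[
k(t)=\int_\Sigma|v_t|^2,\qquad m_\chi(t)=\frac12\int_\Sigma\chi\left(|\nabla v|^2-|v_t|^2\right).
\]
Let $S=\nabla v\otimes\nabla v-\frac12|\nabla v|^2g_\Sigma$ be the trace-free stress tensor of the slice. Stationarity, applied to the fields $\psi(t)\chi\p_t$ and $\psi(t)X$ with $X$ tangent to $\Sigma$, gives
\begin{align}
m_\chi'&=-\int_\Sigma v_t\cdot\nabla_{\nabla\chi}v-\kappa\int_\Sigma\chi|v_t|^2,\label{cons}\\
\int_\Sigma S\cdot\nabla X&=\left(\frac d{dt}-\kappa\right)\int_\Sigma v_t\cdot\nabla_Xv+\frac12\int_\Sigma|v_t|^2\operatorname{div}X\label{stress}
\end{align}
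in the sense of distributions. In case (S), we have $m_1(t)=\Theta(0,e^{-4-t})$ and $m_1'=-k$. In case (T), the two identities combine to give
\begin{equation}\label{virial}
m_\chi''=\frac12\int_\Sigma|u_t|^2\Delta\chi-\int_\Sigma S\cdot\nabla^2\chi .
\end{equation}

Consider case (T) further. Stationarity with the field $\psi(t)^2\chi(y)y$, where $\psi,\chi$ are cutoffs, and Cauchy--Schwarz give $\int k\le C\int|y|^2|du|^2\le C\delta^2$. For fixed $\rho>0$ and small $\delta$, Theorem \ref{thm:epsreg} gives
\begin{equation}\label{offaxis}
|d^ju|\le C_{j,\rho}\,\delta\qquad\text{on }\{\rho\le|y|\le5,\ |t|\le4\}.
\end{equation}
Fix a radial cutoff $\chi_0$ supported in $D_5$ and equal to $1$ on $D_4$. By \eqref{cons} and \eqref{offaxis}, $m_{\chi_0}$ is constant up to $O(\delta^2)$. It follows that
\begin{equation}\label{mass}
\m(p,r)=m_{\chi_0}(t)+O_r(\delta^2)\qquad\text{if }r\le1,\ |p|\le1,\ \dist(p,\ell)=O(\delta).
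\end{equation}
Indeed, the weight $\varphi(|x-p|^2/r^2)$ differs from $\varphi((t-t_p)^2/r^2)\chi_0(y)$ by $O_r(|y|^2+\dist(p,\ell)^2)$. Taking $p=0$ and $r=1$ first bounds $m_{\chi_0}$, hence the total energy, and the general case follows.

In both (S) and (T), we therefore have
\begin{equation}\label{basic}
\int_{-4}^4k\,dt\le C\delta^2,\qquad\int_\Sigma|\nabla v|^2\le C+k(t).
\end{equation}

\section{A finite-dimensional \L ojasiewicz inequality}\label{sec:finite}

This section is independent of harmonic maps.

\subsection{Dulac functions}
For a real Banach space $B$, let $\G^\sigma_p(B)$ be the Banach space of formal series $\Phi=\sum\Phi_\alpha X^\alpha$ in $p$ variables with
\[
\|\Phi\|=\sum_\alpha\|\Phi_\alpha\|(|\alpha|!)^{-\sigma}<\infty .
\]
Bounded multilinear maps extend to these spaces with the same norm. Write $\Phi^{<\nu}$ for the sum of the terms of degree less than $\nu$. Then
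\begin{equation}\label{trunc}
\|\Phi^{<\nu}(X)\|\le\|\Phi\|\qquad\text{if }\max|X_i|\le\nu^{-\sigma}.
\end{equation}

\begin{defn}\label{defn:dulac}
An analytic map $\D:[L_0,\infty)\to B$ is a \emph{Dulac function} if it extends holomorphically to a sector $\{|\arg\zeta|<\theta,\ |\zeta|>L_1\}$, and there is a series $\hat\D\in\G^\sigma_2(B)$, for some $\sigma$, with the following property. For each $A>1$ there exists $c>0$ such that
\[
\left\|\D(\zeta)-\hat\D^{<|\zeta|^A}\left(e^{-\zeta/10},\zeta e^{-\zeta/10}\right)\right\|\le\exp(-c|\zeta|^A)
\]
for all large $\zeta$ in the sector.
\end{defn}

By \eqref{trunc}, multiplying the order of truncation by a constant does not affect this condition. The shifted function
\[
\D^\sharp(\zeta)=\D(\zeta+\cdot)\in H^\infty(\{|z|<1\};B)
\]
is again a Dulac function for large $\zeta$, with series $\hat\D(e^{-z/10}X_1,e^{-z/10}(X_2+zX_1))\in\G_2^{\sigma+1}$. Hence so is $\D'$. Note also that $\D(\infty)$ exists and that $\|\D'(L)\|\le Ce^{-L/30}$.

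A \emph{basic function} is a real function of the form
\[
F(x,L)=G(x,\D_1(L_1),\dots,\D_m(L_m)).
\]
Here $x$ ranges over a compact box, each $L_i$ ranges over a closed half-line, the $\D_i$ are Dulac functions, and $G$ is analytic near the closure of the set of its arguments. Partial derivatives of basic functions are basic.

\begin{thm}\label{thm:finite}
Let $F$ be a basic function and $E_*\in\R$. There exist $c>0$ and a Dini modulus $\omega$ such that
\[
|F-E_*|\le\omega\Big(|\p_xF|+\sum_ie^{L_i/30}|\p_{L_i}F|\Big)
\]
at all interior points where $|F-E_*|<c$.
\end{thm}

\begin{rmk}
For $F=e^{-L}(xL-1)$, along the curve $x=1/(L-1)$, we have $\p_LF=0$ and $F\sim\delta/\log^2\delta$ with $\delta=\p_xF$. So $\omega$ cannot always be a power, and a loss of one logarithm in the gradient could destroy the Dini condition.
\end{rmk}

The main step is to show that equations built from basic functions have finitely many isolated solutions. Given a sequence of distinct solutions, we will construct a curve of solutions through most of them.

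\subsection{Systems of curves}
Fix a nonprincipal ultrafilter on $\N$. Statements about sequences are understood to hold for a set of indices $k$ in the ultrafilter, and limits are taken along it. A \emph{number} is a sequence of reals, that is, an element of the ordered field ${}^*\R$.

Let $\Pi=\{s\in\C:\dist(s,[0,\infty))<\theta\}$. The constant $\theta>0$ will be decreased finitely many times. A $B$-valued \emph{quantity} $f$ is a sequence of holomorphic maps $f_k:\Pi\to B_\C$ that are real on the real axis. We write $f\to b$ if $\sup_\Pi\|f_k-b\|\to0$. For scalars, $f\prec g$ means $f/g\to0$, $f\sim g$ means $f/g\to1$, and $f\asymp g$ means that $f/g$ has a finite nonzero limit. The same symbols are used for numbers, and the $\asymp$-class of a number is its \emph{order}.

Call a scalar quantity $\lambda$ \emph{positive} if $\lambda(0)\to+\infty$, both $\Re\lambda$ and $\Re\lambda'$ are positive on $\Pi$, and each $\lambda_k$ is unbounded on $[0,\infty)$. By the Schwarz--Pick lemma, after decreasing $\theta$ by an absolute factor, we have
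\begin{equation}\label{harnack}
|\arg\lambda|,\ |\arg\lambda'|<\pi/8,\qquad|\lambda|\ge\lambda(0)/2 .
\end{equation}
We arrange this whenever new positive quantities are introduced. In particular $e^{-\lambda}\to0$.

\begin{defn}
A \emph{scale} is a finite-dimensional $\Q$-vector space $\Lambda$ of scalar quantities such that, for nonzero $\lambda,\mu\in\Lambda$:
\begin{itemize}
\item one of $\pm\lambda$ is positive;
\item if $\lambda(0)/\mu(0)\to c\in\R$, then $\lambda/\mu\to c$ and $\lambda'/\mu'\to c$.
\end{itemize}
The quantities $e^\lambda$, $\lambda\in\Lambda$, are its \emph{monomials}. A \emph{system} with scale $\Lambda$ assigns to each Banach space $B$ a vector space $\HH(B)$ of $B$-valued quantities such that:
\begin{itemize}
\item[(H1)] $\HH(B)$ contains $B$ and is stable under multiplication by monomials;
\item[(H2)] if $f\in\HH(B)$, $f\to b$, and $G$ is analytic near $b$ with values in $B'$, then $G(f)\in\HH(B')$;
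\item[(H3)] for each nonzero $f\in\HH(B)$, there exists $\lambda\in\Lambda$ with $e^{-\lambda}f\to b\ne0$.
\end{itemize}
\end{defn}

We call $b$ in (H3) the \emph{leading coefficient} of $f$. The trivial system has $\Lambda=0$ and $\HH(B)=B$. Any system is closed under bounded multilinear maps, and $\K=\HH(\R)$ is a field. By (H3), an element of $\K$ that vanishes at $s=0$ vanishes identically, and the relations $\prec,\sim,\asymp$ in $\K$ can be tested at $s=0$.

\begin{lemma}\label{lemma:scale}
Let $x$ be a number such that $x-\lambda(0)$ is infinite for every $\lambda\in\Lambda$. There is a scale $\Lambda\oplus\Q\xi$ with $\xi(0)=x$.
\end{lemma}
\begin{proof}
Only finitely many orders occur in the finite-dimensional space $\Lambda(0)+\Q x$. Replacing $x$ by $\pm(x-\lambda(0))$, we may assume that $x>0$ has the lowest order in $x+\Lambda(0)$.

If $\Lambda=0$, put $\xi=x+s$. If $x\asymp\mu(0)$ for a positive $\mu\in\Lambda$, or if $x\prec\mu(0)$ for a positive $\mu$ of lowest order, put $\xi=x\mu/\mu(0)$. Otherwise, take a positive $\lambda$ of the highest order below that of $x$, and put
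\[
\xi=x+R\,(\lambda-\lambda(0)).
\]
Here the number $R$ tends to infinity so slowly that $R\lambda(0)\le x$, and $R\lambda\prec\mu$, $R\lambda'\prec\mu'$ for all $\mu\in\Lambda$ of higher order. By \eqref{harnack}, we then have $\lambda\prec\xi\prec\mu$ and $\lambda'\prec\xi'\prec\mu'$.

In every case $\xi$ is positive, and it compares with the elements of $\Lambda$ as required. By the minimality of $x$, leading terms do not cancel in any sum $\xi+\mu$ with $\mu\in\Lambda$. So $\Lambda\oplus\Q\xi$ is a scale.
\end{proof}

\begin{lemma}\label{lemma:adjoin}
Given a system and a number $x$, there is a larger system whose field $\K'$ satisfies $x\in\K'(0)$. Its scale is either $\Lambda$ or $\Lambda\oplus\Q\xi$. In the second case $\xi(0)=\log|x-c(0)|$ for some $c\in\K$, and the order of $x-c(0)$ does not occur in $\K(0)$.
\end{lemma}
\begin{proof}
Assume $x\notin\K(0)$. We will define $\HH'(B)$ as the set of quantities
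\begin{equation}\label{rep}
e^\lambda G(f,X_1,\dots,X_q),
\end{equation}
where $\lambda$ lies in the new scale, $G$ is analytic at $0$, $f\to0$ belongs to the old system, and the $X_i\to0$ are certain new quantities. Sums are handled by factoring out the larger monomial. To verify (H2) and (H3), it suffices to show that each nonzero element has a representation \eqref{rep} with $G(0)\ne0$. Below, $\ell^1_r(B)$ is the space of power series with $\sum\|b_j\|r^j<\infty$.

\vspace{1mm}
\noindent\emph{Case 1: for some $c\in\K$, the order of $x-c(0)$ does not occur in $\K(0)$.} Apply Lemma \ref{lemma:scale} to $\log|x-c(0)|$, and allow as $X_i$ all monomials of $\Lambda\oplus\Q\xi$ that tend to zero. The number $x$ is the initial value of $c\pm e^\xi$.

Write $X_i=e^{-\lambda_i}$ with $\lambda_i\in\Lambda+n_i\xi/n_0$, where $n_i\in\Z$ and $n_0\in\N$. Let $X$ be the largest of the $X_i^{1/n_i}$ with $n_i>0$, and $Y$ the largest of the $X_i^{1/|n_i|}$ with $n_i<0$. Then $XY\in\K$, and each $X_i$ is a power of $X$ or $Y$ times a bounded element of $\K$. Expanding $G$ and absorbing the powers of $XY$, we obtain
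\[
G(f,X_1,\dots,X_q)=\sum_{j\ge0}f_jX^j+\sum_{j\ge1}f_{-j}Y^j,
\]
where a sum is omitted if the corresponding variable is absent. By (H2), both coefficient sequences lie in $\HH(\ell^1_r(B))$ for small $r$.

If the first sequence is nonzero, it equals $e^\mu(g+o(1))$ with $g\ne0$. Let $j_0$ be the first index with $g_{j_0}\ne0$. The tail $\sum_{j\ge j_0}f_jX^j$ has a representation of the desired kind, with monomial $e^\mu X^{j_0}$. So does each nonzero term with $j<j_0$. The same applies to the second sum. The finitely many monomials obtained in this way involve different multiples of $\xi$, so one of them dominates the others. Factor it out.

\vspace{1mm}
\noindent\emph{Case 2: the order of every $x-c(0)$ occurs in $\K(0)$.} These orders form a countable set. It has no lowest element, since a leading term can always be subtracted. Choose $c_j,a_j\in\K$ with $x-c_j(0)\sim a_j(0)$ and $a_{j+1}\prec a_j$, so that the $a_j$ are coinitial in this set. Put
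\[
x^j=c_j+a_j\,\frac{x-c_j(0)}{a_j(0)}.
\]
Then $x^j(0)=x$, and $x^j-c_i\sim a_i$ on $\Pi$ for $i\le j$. Letting $j=j(k)\to\infty$ slowly, we obtain a quantity $\tilde x$ with $\tilde x(0)=x$ and $\tilde x-c_i\sim a_i$ for all $i$. For any $c\in\K$, it follows that $\tilde x-c\sim c_j-c\in\K$ when $j$ is large.

Keep the scale $\Lambda$, and allow as $X_i$ all quantities $(\tilde x-c)/a$ with $a,c\in\K$ that tend to zero. Of any two, one is an affine function of the other with bounded coefficients in $\K$. So it suffices to consider $h(X)$ for a single such $X$, where $h\in\HH(\ell^1_r(B))$ and, after division by a monomial, $h\to g\ne0$.

We use induction on the order of vanishing $j$ of $g$ at $0$. If $j=0$, we are done. Otherwise choose a functional $\phi\in B^*$ with $\phi(g_j)=1$. The implicit function theorem and (H2) give $c\in\K$ with $c\to0$ and $\phi(h^{(j-1)}(c))=0$. Write $X-c=a(1+X')$, where $a\in\K$, $a\to0$, and $X'$ is again an allowed quantity. The leading coefficient of $Z\mapsto h(c+aZ)$ in $\ell^1_2(B)$ is a polynomial $\tilde g$ of degree at most $j$. If its degree is $j$, then $\phi(\tilde g_j)\ne0$ and $\phi(\tilde g_{j-1})=0$, so $\tilde g$ is not a multiple of $(Z-1)^j$. Hence $\tilde g$ vanishes at $Z=1$ to order less than $j$. Apply the induction hypothesis to $h(c+a+aX')$.
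\end{proof}

The next lemma is the only place where Definition \ref{defn:dulac} is used in full.

\begin{lemma}\label{lemma:exp}
Suppose that $\tau=\tau_0e^s$ is a monomial, where $\tau_0$ is a number, and that $\lambda\prec\tau$ for all $\lambda\in\Lambda$. Let $\ell_1,\dots,\ell_p\in\K$ be such that the limits of $\ell_i/\tau$ are finite and $\Q$-linearly independent. Then $\Lambda'=\Lambda\oplus\bigoplus\Q\ell_i$ is a scale.

Given finitely many Dulac functions $\D$, there is a larger system with scale $\Lambda'$ that contains $\D(\zeta)$ for every $\zeta\in\K\cap(\Lambda'+\R)$ with $\lim\zeta/\tau>0$.
\end{lemma}
\begin{proof}
Put $\mathsf v(\lambda)=\lim\lambda/\tau$ for $\lambda\in\Lambda'$, so that $\ker\mathsf v=\Lambda$. On a smaller strip, Cauchy's estimate gives $\lambda'/\tau\to\mathsf v(\lambda)$. Hence $\Lambda'$ is a scale.

Take $\theta$ smaller than the angles of the given sectors, and fix $A>\max\{1,\pi/(2\theta)\}$. Call a sequence of functions on $\Pi$ \emph{negligible} if it is bounded by $\exp(-c|\tau|^A)$ for some real $c>0$, and write $\equiv$ for equality up to a negligible error. By the Phragm\'en--Lindel\"of principle in the sector $|\arg\tau|<\theta$, applied for each $k$,
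\begin{equation}\label{PL}
\text{a negligible quantity is zero.}
\end{equation}

A monomial $e^{-\lambda}$ is \emph{small} if $\mathsf v(\lambda)>0$. It is then bounded by $e^{-c|\tau|}$, while every monomial is bounded by $e^{C|\tau|}$. For $\Phi\in\HH(\G^\sigma_q(B))$ and a tuple $X$ of small monomials, put $[\Phi](X)=\Phi^{<|\tau|^A}(X)$. By \eqref{trunc}, terms of degree at least $c|\tau|^A$ contribute negligibly to this sum. Define $\HH'(B)$ to be the set of quantities
\[
h\equiv e^\lambda[\Phi](X),\qquad\lambda\in\Lambda',
\]
with $\sigma$, $q$, $\Phi$ and $X$ arbitrary.

\vspace{1mm}
\noindent\emph{Change of variables.} Given small monomials $X_1,\dots,X_q$, we claim that there are small monomials $Y_i=e^{-\eta_i}$, with $\eta_1,\dots,\eta_p$ a basis of $\Lambda'/\Lambda$, such that
\[
X_j=a_jY^{\beta_j},\qquad0\ne\beta_j\in\N_0^p,\quad a_j\in\K,\quad a_j\to0.
\]
Choose a basis of rational linear forms on $\Lambda'/\Lambda$ that are close to $\mathsf v$ and contain $\mathsf v$ in the interior of their cone. Let the $\eta_i$ be the dual basis divided by a suitable integer. Subtracting a large element of $\Lambda$ from each $\eta_i$ makes $a_j\to0$, which proves the claim.

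The substitution $(\Phi,a)\mapsto\Phi(aY^\beta)$ is linear in $\Phi$ and analytic for $|a_j|<1$, with values in $\G^\sigma_p(B)$. So $[\Phi](X)\equiv[\Psi](Y)$ with $\Psi\in\HH(\G_p^\sigma(B))$. If $\Phi$ is bounded, then $\Psi$ tends to the constant series $\lim\Phi_0$. Using common variables and factoring out the larger monomial, we see that $\HH'(B)$ is a vector space. It clearly satisfies (H1).

\vspace{1mm}
\noindent\emph{Proof of (H3).} Let $h\equiv e^\lambda[\Psi](Y)$ be nonzero. By \eqref{PL} we have $\Psi\ne0$, so by (H3) for $\HH$ some coefficient $\Psi_\alpha$ is nonzero. The values $\mathsf v(\alpha\cdot\eta)$ are distinct and tend to infinity with $|\alpha|$. Let $\alpha_0$ give the least value among the nonzero coefficients. The monomials of larger value form an ideal with finitely many generators $Y^{\alpha_j}$. Hence
\[
\Psi=\Psi_{\alpha_0}Y^{\alpha_0}+\sum_jY^{\alpha_j}\Psi^j,
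\]
where each $\Psi^j\in\HH(\G^{\sigma+1}_p(B))$ is the image of $\Psi$ under a bounded linear map. Let $\Psi_{\alpha_0}=e^\mu(b+o(1))$ with $b\ne0$. The monomials $Y^{\alpha_j-\alpha_0}$ remain small after multiplication by any old monomial. Treating them as new variables, and changing variables once more, we obtain
\begin{equation}\label{normal}
h\equiv e^{\lambda+\mu}Y^{\alpha_0}[\Xi](Z),\qquad\Xi\to b.
\end{equation}
By \eqref{trunc}, this proves (H3).

\vspace{1mm}
\noindent\emph{Proof of (H2).} If $h\to b$, the monomial in \eqref{normal} equals $1$ or tends to zero. It can be absorbed into $\Xi$ or treated as a new variable, so $h\equiv[\Xi](Z)$ with $\Xi\to b$. An analytic map $G$ acts analytically on Gevrey series near the constant $b$, so $G(\Xi)$ belongs to $\HH$. For $\nu=|\tau|^A$, the function $G(\Xi^{<\nu})-G(\Xi)^{<\nu}$ is bounded on the polydisk of radius $\nu^{-\sigma}$ and vanishes to order $\nu$ at its center. By the Schwarz lemma, $G(h)\equiv[G(\Xi)](Z)$.

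Finally, $e^{-\zeta/10}$ and $\zeta e^{-\zeta/10}$ can each be written as a small monomial times an element of $\K$ that tends to zero. So $\D(\zeta)$ belongs to $\HH'$ by Definition \ref{defn:dulac}.
\end{proof}

\begin{prop}\label{prop:system}
Let finitely many numbers $x_i$, positive infinite numbers $\zeta_j$, and Dulac functions $\D_j$ be given. There is a system in which the $x_i$ and $\zeta_j$ are initial values of elements of $\K$, denoted by the same letters, and which contains each $\D_j(\zeta_j)$.
\end{prop}
\begin{proof}
Let $V$ be the $\Q$-span of the $\zeta_j$ modulo finite numbers. Filter it by order: $0=V_0\subset V_1\subset\dots\subset V_q=V$. Starting from the trivial system, we construct for $i=1,\dots,q$ a system with these properties.
\begin{itemize}
\item Each class in $V_i$ contains $\ell(0)$ for some $\ell\in\K\cap\Lambda$.
\item There is a monomial $\tau=\tau_0e^s$ whose order is the highest order in both $V_i$ and $\Lambda$.
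\item For each $\zeta_j\in V_i$, there is $\tilde\zeta_j\in\K$ such that $\tilde\zeta_j(0)-\zeta_j\to0$ and $\D_j^\sharp(\tilde\zeta_j)$ lies in the system.
\end{itemize}

To pass from $i$ to $i+1$, let positive numbers $\ell_1,\dots,\ell_p$ represent a basis of $V_{i+1}/V_i$. Consider them in turn. If $\ell_j$ is at finite distance from $\K(0)$, replace it by a nearby element of $\K$. Otherwise adjoin it by Lemma \ref{lemma:adjoin}. If the scale grows at this step, then $\ell_j-c(0)$ is infinite. It is also $O(\ell_j)$, since otherwise it would have the order of $c(0)$. Thus $\xi(0)=O(\log\ell_1)$.

Now $\ell_1\asymp e^\mu$ for a positive $\mu\in\Lambda$. Every element of the scale is $O(|\tau|+|\mu|)$, and is therefore $\prec e^\mu$. If $i=0$, the term $\tau$ is absent and $\mu'=1$, by the first case of Lemma \ref{lemma:scale}. If $i\ge1$, then $\mu-\log\tau$ is positive, so $\mu'>1$ on the real axis.

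Since $\Re\mu'>0$ on the convex set $\Pi$, each $\mu_k$ is univalent. By Koebe's theorem, the image of $\mu-\mu(0)$ contains the strip with parameter $\theta/4$. Take $\mu-\mu(0)$ as the new variable $s$. By \eqref{harnack}, positive quantities stay positive, so we again have a system. The new $\tau=e^\mu$ and the $\ell_j$ satisfy the hypotheses of Lemma \ref{lemma:exp}. Applying that lemma to the functions $\D_j^\sharp$ completes the step.

Finally, adjoin all $x_i$ and $\zeta_j$ by Lemma \ref{lemma:adjoin}. Then $\D_j(\zeta_j)=\D^\sharp_j(\tilde\zeta_j)(\zeta_j-\tilde\zeta_j)$ lies in the system by (H2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}
We use the following two results.
\begin{itemize}
\item (Wilkie \cite{Wilkie}.) Consider an expansion of the ordered real field by everywhere defined $C^\infty$ functions. If the members of each quantifier-free definable family of sets have a bounded number of connected components, then the expansion is o-minimal.
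\item (Kurdyka \cite[Theorem 1]{Kur}.) Let $f>0$ be a $C^1$ function on a bounded open set, definable in an o-minimal structure. There exist $c>0$ and a positive, increasing, definable $C^1$ function $\psi$ on $(0,c)$ such that $\psi'(f)|\nabla f|\ge1$ wherever $f<c$.
\end{itemize}

Turn each basic function into an everywhere defined analytic function, by parametrizing $[-1,1]$ with $2z/(1+z^2)$ and $[L_0,\infty)$ with $L_0+z^2$. A \emph{term} is any composition of these functions, real polynomials, and $1/(1+z^2)$. Terms are closed under partial differentiation.

\vspace{1mm}
\noindent\emph{Step 1. The common zero set of finitely many terms has finitely many isolated points.}
Let $P_k$ be distinct common zeros. Apply Proposition \ref{prop:system} to the coordinates of $P=(P_k)$, and to all infinite arguments of Dulac functions that arise in evaluating the terms at $P$. This gives curves $P_k(s)$ with coordinates in $\K$ and $P_k(0)=P_k$.

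Each subterm, evaluated along these curves, is an element of $\K$. This follows by induction from (H2), because elements of $\K$ are determined by their initial values, and a Dulac function is analytic at the limit of any finite argument. The given terms vanish at $s=0$, so they vanish along the curves.

Since the $P_k$ are distinct, some coordinate is not a real constant. By (H3), this coordinate, or its difference from its limit, is $\asymp e^\lambda$ with $\lambda\ne0$. So the curves are nonconstant, and the $P_k$ are not all isolated.

\vspace{1mm}
\noindent\emph{Step 2. If $f:\R^q\times\R^p\to\R^q$ is given by terms, the number of nondegenerate zeros of $f(\cdot,y)$ is bounded independently of $y$.}
We follow Lion \cite{Lion} and use induction on $p$. The case $p=0$ is Step 1. After adding an unknown $x_0$ and the equation $x_0\det\p_xf=1$, we may assume that all zeros are nondegenerate.

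Write $y=(y',y_p)$. For fixed $y'$, the zero set is a closed embedded curve $Z_{y'}$, and $y_p$ is injective on each of its components. By the theorems of Sard and Fubini, there is a point $c$ such that the squared distance from $c$ is a Morse function on $Z_{y'}$ for almost every $y'$. Each component contains a critical point. These are nondegenerate zeros of the Lagrange multiplier equations, whose only parameters are $y'$. The induction hypothesis gives a uniform bound for almost every $y'$. It holds for every $y$, since nondegenerate zeros persist under perturbation.

\vspace{1mm}
\noindent\emph{Step 3. Terms generate an o-minimal structure.}
A quantifier-free definable family is a projection of a family $\{f(\cdot,y)=0\}$ with $f$ a term. We bound the components by the usual argument (cf.\ \cite{Kho}). Suppose that such a set has at least $j$ components. For large $R$ and small $\epsilon>0$, so does the compact set
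\[
\{f^2+\epsilon|x|^2\le\epsilon R^2\}.
\]
For generic $(\epsilon,R)$ its boundary is smooth, and a generic linear function has at least $j$ nondegenerate critical points on it. Step 2 bounds $j$, and Wilkie's theorem applies.

\vspace{1mm}
Since $e^{-L/10}$ is a Dulac function, $F$ is a definable function of the bounded variables $(x,e^{-L_i/30})$. Apply Kurdyka's theorem to $|F-E_*|$ on the set where it is positive. The definable function $\psi'$ is monotone near zero. If it is increasing there, replace it by a constant upper bound. Then
\[
|F-E_*|\le\omega_0(|\nabla F|),\qquad\omega_0(\delta)=|\{s\in(0,c):\psi'(s)\ge1/\delta\}| .
\]
Finally $\int_0^\infty\omega_0(\delta)\delta^{-2}d\delta=\int_0^c\psi'<\infty$. \qed

\section{Estimates in neck regions}\label{sec:neck}

\subsection{Harmonic necks}
Translate a point of $N$ to the origin. All constants below are uniform in the choice of this point. For $L\ge8$, let $C_L=[0,L]\times S^1$, with coordinates $(s,\theta)$, and put $s^*=\min\{s,L-s\}$. Write $\bar w(s)$ for the mean of $w$ over $\{s\}\times S^1$. Define
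\[
\|f\|_Y=\sup_se^{s^*/10}\|f\|_{C^{0,1/2}([s,s+1]\times S^1)},\qquad\|w\|_X=\|w\|_\infty+\|\nabla w\|_Y+\|\nabla^2w\|_Y .
\]
The \emph{data} of $w$ are
\[
\dat w=(a_0,a_1,\beta)=\left(w(0,\cdot),\ w(L,\cdot)-\bar w(L),\ e^{L/10}\bar w'(L/2)\right).
\]
We measure $a_0$ and $a_1$ in the norm $\sum\langle j\rangle^3|\hat a(j)|$, where $\langle j\rangle=1+|j|$. Let $\mathcal A$ be the resulting Banach space of data.

The equation $\Delta w=f$ has a unique solution with given data, and
\begin{equation}\label{linear}
\|w\|_X\le C\left(\|a_0\|+\|a_1\|+e^{L/20}|\bar w'(L/2)|+\|f\|_Y\right)
\end{equation}
with $C$ independent of $L$. For the mean, this follows by integrating $\bar w''=\bar f$ from $L/2$. For the remainder, the Green and Poisson kernels decay like $e^{-|s-s'|}$, and Schauder estimates apply.

The map $w\mapsto\Gamma(w)(\nabla w,\nabla w)$ is analytic from a fixed ball in $X$ to $Y$, and vanishes to second order at $0$. By the contraction principle, there is $\eps_2>0$ such that, for complex data with $\|a\|<\eps_2$, the problem
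\[
\T(U)=0,\qquad\dat U=a
\]
has a unique small solution $U=U_L(a)$, holomorphic in $a$. Moreover, whenever $\|w\|_X$ and $\|\dat w\|$ are small,
\begin{equation}\label{stability}
\|w-U_L(\dat w)\|_X\le C\|\T(w)\|_Y .
\end{equation}

Let $O=([1,2]\sqcup[L-2,L-1])\times S^1$, regarded by translation as a fixed surface. Define $\D(L)$ to be the map
\[
a\mapsto\left(U_L(a)|_O,\ E\big(U_L(a),[2,L-2]\times S^1\big)\right)\in H^5(O)\times\C .
\]
We view $\D(L)$ as an element of the Banach space of bounded holomorphic maps on $\{\|a\|<\eps_2\}$ that are real on real data.

\begin{prop}\label{prop:dulac}
If $\eps_2$ is sufficiently small, then $\D$ is a Dulac function on $[9,\infty)$.
\end{prop}
\begin{proof}
Adjoin to $U$ a component $\phi$ with zero data that satisfies $\Delta\phi=\frac12|\nabla U|^2$, the norm being that of the target metric. The enlarged system has the same form as before, and the energy on $[2,L-2]\times S^1$ is a difference of two fluxes of $\phi$ within $O$. So it suffices to treat $U_L(a)|_O$.

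\vspace{1mm}
\noindent\emph{Step 1. Complex lengths.} Let $\chi$ be a smooth function on $[0,1]$ that equals $0$ on $[0,\frac14]$, $\frac12$ near $\frac12$, and $1$ on $[\frac34,1]$. Pull the problem on $C_\zeta$ back to $C_L$ by $s\mapsto s+(\zeta-L)\chi(s/L)$. The resulting equation makes sense for complex $\zeta$. Its linear part differs from $\Delta$ by an operator $X\to Y$ of norm $O(|\zeta-L|/L)$. The middle condition becomes $\bar U'(L/2)=e^{-\zeta/10}\beta$, which is controlled in \eqref{linear} as long as $\Re\zeta\ge L/2$. Hence $\D$ extends holomorphically, with a uniform bound, to the disks $|\zeta-L|<cL$.

\vspace{1mm}
\noindent\emph{Step 2. An algebra of expansions.} Put $z=s+\sqrt{-1}\,\theta$, so that the equation reads
\[
\p\dbar U+\Gamma(U)(\p U,\dbar U)=0 .
\]
Let $\epsilon=e^{-L/10}$, $T=\epsilon s$ and $l=\epsilon L$. Let $e_j=e^{jz}$ for $j\le0$, and $e_j=e^{j(z-L)}$ for $j\ge0$. Then
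\[
e_ie_j=\epsilon^{10c(i,j)}e_{i+j},\qquad c(i,j)=\tfrac12(|i|+|j|-|i+j|).
\]

Now regard $\epsilon,T,l$ as independent variables. Fix an integer $\nu\ge10$ and put $r=1/(2\nu)$. All constants below are independent of $\nu$. Give power series in $(\epsilon,T,l)$ the $\ell^1$ norm with radii $(r,1,1)$. The series
\[
U=\sum_{i,j\in\Z}U_{ij}(\epsilon,T,l)\,e_i\bar e_j,\qquad\|U\|=\sum\langle i\rangle^3\langle j\rangle^3\|U_{ij}\|,
\]
form a Banach algebra under the product rule above. On the coefficient $U_{ij}$, the operators $\p$ and $\dbar$ act as $i+\frac12\epsilon\p_T$ and $j+\frac12\epsilon\p_T$.

Let $\pi$ denote truncation to degree less than $\nu$ in $(\epsilon,T,l)$. Put $n(0)=r$, and $n(i)=|i|$ for $i\ne0$. For $U=\pi U$, define
\[
\|U\|_1=\sum\langle i\rangle^3\langle j\rangle^3\left(\|U_{ij}\|+\frac{\|(\p U)_{ij}\|}{n(i)}+\frac{\|(\dbar U)_{ij}\|}{n(j)}\right).
\]
Let $\mathcal F$ consist of the series $f$ such that each $f_{ij}$ is divisible by one power of $\epsilon$ for each of $i,j$ that vanishes, and
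\[
\|f\|_{\mathcal F}=\sum\langle i\rangle^3\langle j\rangle^3\frac{\|f_{ij}\|}{n(i)n(j)}<\infty .
\]
We claim that
\begin{equation}\label{null}
\|g\,\p U\,\dbar V\|_{\mathcal F}\le C\|g\|\,\|U\|_1\|V\|_1 .
\end{equation}
The divisibility holds because $(\p U)_{0j}$, $(\dbar V)_{i0}$, and $e_ie_{-i}$ for $i\neq0$, are divisible by $\epsilon$. The bound follows by applying
\[
n(i)\,r^{10c(i,i')}\le C\,n(i+i')
\]
to each of the two indices. This inequality is clear when $c(i,i')=0$, and otherwise follows from $|i|\le|i+i'|+c(i,i')$.

On truncated series, $\frac12\epsilon\p_T$ has norm at most $\frac14$. So $i+\frac12\epsilon\p_T$ has an inverse of norm at most $2/|i|$ when $i\ne0$. When $i=0$, it has the right inverse $2\epsilon^{-1}\int_0^T$ on multiples of $\epsilon$, with norm at most $2/r$. These operators preserve the degree. Composing two of them, with any integration performed last, gives a right inverse $P$ of $\p\dbar$ on $\pi\mathcal F$ such that
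\begin{equation}\label{goursat}
\|Pf\|_1\le C\|f\|_{\mathcal F}.
\end{equation}

\vspace{1mm}
\noindent\emph{Step 3. Approximate solutions.} For $\alpha=(\alpha_0,\alpha_1,\beta)\in\mathcal A$, put
\[
U^0=\hat\alpha_0(0)+\beta T+\sum_{j>0}\left(\hat\alpha_0(-j)e_{-j}+\hat\alpha_0(j)\bar e_{-j}+\hat\alpha_1(j)e_j+\hat\alpha_1(-j)\bar e_j\right).
\]
By \eqref{null} and \eqref{goursat}, the equation
\[
U=U^0-P\pi f,\qquad f=\Gamma(U)(\p U,\dbar U),
\]
has a solution for $\alpha$ in a fixed ball. It is holomorphic in $\alpha$, and $\|f\|_{\mathcal F}\le C\|\alpha\|^2$.

Define the data of a series by formally setting $s=0$, $L$ or $L/2$. Thus $T$ becomes $0$, $l$ or $l/2$, and $e^{-L}$ becomes $\epsilon^{10}$. For example, the third component is
\[
\epsilon^{-1}\sum_i\epsilon^{10|i|}(\p U+\dbar U)_{ii}(\epsilon,l/2,l).
\]
The data are holomorphic on the bidisk $|\epsilon|,|l|<r$ and bounded there by $C\|U\|_1$. For our solution they equal $\alpha+O(r^{10}\|\alpha\|+\|\alpha\|^2)$. So we can choose $\alpha=\alpha(a,\epsilon,l)$ holomorphically to make them equal to $a$.

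On $O$ we have $T=\epsilon s$ or $T=l-\epsilon(L-s)$, and $e_i\bar e_j$ decays exponentially in $|i|+|j|$. Restriction to $O$ therefore defines a uniformly bounded holomorphic function $\D_\nu(\epsilon,l)$ on the bidisk, with values in the same space as $\D$.

Now substitute the true values of $\epsilon,T,l$, and suppose that $\gamma=4\nu Le^{-L/10}\le1$. Then
\[
\|\pi f\|_Y\le C\|f\|_{\mathcal F},\qquad\|(1-\pi)f\|_Y\le C\gamma^{\nu-2}\|f\|_{\mathcal F}.
\]
Indeed, $\|e_i\bar e_j\|_Y\le C\langle i\rangle\langle j\rangle$ for $(i,j)\ne(0,0)$, while $f_{00}$ carries a factor $\epsilon^2\le e^{-s^*/10}$. The resulting map $U$ on $C_L$ has data $a$, and satisfies $\Delta U=-4(\pi f)$ and $\T(U)=4(1-\pi)f$. It is small in $X$ by \eqref{linear}. So \eqref{stability} and interior estimates give
\begin{equation}\label{approx}
\|\D(L)-\D_\nu(e^{-L/10},Le^{-L/10})\|\le C\gamma^{\nu-2}.
\end{equation}

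\vspace{1mm}
\noindent\emph{Step 4. Conclusion.} Asymptotic expansions in the functions $L^ie^{-jL/10}$ are unique. By \eqref{approx}, the Taylor coefficients of $\D_\nu$ of degree less than $\nu-2$ are therefore independent of $\nu$. They define a series $\hat\D$. Cauchy's estimate bounds its coefficients of degree $j$ by $C(2j+20)^j$, so $\hat\D\in\G_2^2$.

Fix $A>1$ and a large $L$, and take $\nu=\lceil L^A\rceil+2$. The function
\[
\D(\zeta)-\hat\D^{<L^A}(e^{-\zeta/10},\zeta e^{-\zeta/10})
\]
is bounded on the disk $|\zeta-L|<cL$, by Step 1 and \eqref{trunc}. On the real diameter it is at most $\exp(-L^A)$, by \eqref{approx} and Cauchy's estimate. The two-constants theorem bounds it by $\exp(-c'L^A)$ on the disk of half the radius. These smaller disks cover a sector.
\end{proof}

\subsection{A pre-\L ojasiewicz estimate}
A \emph{frame} consists of a compact surface $K$, possibly disconnected and with boundary, and smooth metrics $g_\eta$ on $K$. The metrics depend analytically, in $C^6$, on a parameter $\eta$ in a neighborhood of a compact box. The boundary circles are grouped into $m$ ordered pairs, and each has a fixed collar on which all $g_\eta$ equal the product metric on $[0,2]\times S^1$.

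Given $L=(L_1,\dots,L_m)$, identify the $i$th pair of collars with the ends $[0,2]\times S^1$ and $[L_i-2,L_i]\times S^1$ of $C_{L_i}$, so that $\p K$ corresponds to $s=2$ and $s=L_i-2$. This produces a closed surface $\Sigma_{\eta,L}$. The sets $O_i\subset C_{L_i}$ form a neighborhood of $\p K$ in $K$. For a map $w$ on a neck, put
\[
H(w,s)=\int_{\{s\}\times S^1}\left(|w_s|^2-|w_\theta|^2\right)d\theta .
\]

\begin{thm}\label{thm:preloj}
There exists $\eps_1(N)>0$ with the following property. For each frame and each $C_0$, there are a finite set $\EE$ and a Dini modulus $\omega$ such that
\[
\dist(E(w),\EE)\le\omega(\delta)
\]
whenever $\delta$ is small and the smooth map $w$ on $\Sigma_{\eta,L}$ satisfies:
\begin{itemize}
\item[(i)] $10\le L_i\le4\log(1/\delta)$ and $\dist(w,N)\le C_0\delta$;
\item[(ii)] $\|w\|_{C^6(K)}\le C_0$, $\ \|\T(w)\|_{C^3(\Sigma_{\eta,L})}\le C_0\delta$, and $|\p_\eta E_{g_\eta}(w,K)|\le C_0\delta$;
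\item[(iii)] on each neck, $|\nabla^jw|\le\eps_1e^{-s^*/4}$ for $1\le j\le6$;
\item[(iv)] on each neck, $|H(w,L_i/2)|\le C_0\delta e^{-L_i/8}$, and $\big|\int_{[s,s']\times S^1}\T(w)\big|\le C_0\delta$ for all $s<s'$.
\end{itemize}
\end{thm}
\begin{proof}
\emph{Step 1. Replacing the necks.} Consider a neck of length $L$, and take as origin any point of $N$ within $\eps_1$ of $w(0,0)$. Solve $\Delta f=\T(w)$ on $C_L$ with zero boundary values. By (iv), each component of $\bar f'$ has oscillation $O(\delta)$, and it vanishes somewhere. The mean-free part of $f$ is $O(\delta)$ by (ii). Hence
\[
\|\nabla f\|_{C^{1,1/2}}\le C\delta,\qquad|f|\le C\delta s^*.
\]
By (i), we have $\delta\le\delta^{1/2}e^{-L/8}$. So $\tilde w=w-f$ has $X$-norm and data at most $C(N)\eps_1$, and
\[
\T(\tilde w)=\Gamma(\tilde w)(\nabla\tilde w,\nabla\tilde w)-\Gamma(w)(\nabla w,\nabla w)
\]
has $Y$-norm $O(\delta)$. Let $U=U_L(\dat\tilde w)$. By \eqref{stability} and interior estimates,
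\begin{equation}\label{close}
|\nabla(w-U)|\le C\delta,\qquad|w-U|\le C\delta(1+s^*),\qquad\|w-U\|_{H^5(O)}\le C\delta .
\end{equation}

\vspace{1mm}
\noindent\emph{Step 2. Lyapunov--Schmidt reduction.} Let $z=(h,\beta_1,\dots,\beta_m)\in H^5(K,\R^n)\times\R^{nm}$. The traces of $h$ at $s=0$ and $s=L_i$, together with $\beta_i$, determine data $a_i(z)\in\mathcal A$. The trace map is compact, since $H^{9/2}(S^1)$ embeds compactly in the space used for $a_0$ and $a_1$. Define
\[
\Psi(z,\eta,L)=\Big(\T_{g_\eta}(h),\ \big(h-U_{L_i}(a_i(z))\big)\big|_{O_i}\Big)\in H^3(K)\times\prod_iH^5(O_i).
\]
Let $W(z,\eta,L)$ be the map on $\Sigma_{\eta,L}$ obtained by passing from $h$ to $U_{L_i}(a_i(z))$ with a fixed cutoff inside each $O_i$. Then $\Psi$, $W|_K$ and $E(W)$ are analytic functions of $(z,\eta,\D(L_1),\dots,\D(L_m))$.

Step 1 associates to $w$ a point $z_w$, with $h=w|_K$ and $\|\Psi(z_w,\eta,L)\|\le C\delta$. By (ii), the limit points of $(z_w,\eta,L)$ as $\delta\to0$ form a compact set, if we allow $L_i=\infty$. So it suffices to work near one limit point. There $\Psi=0$.

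At this point, $\p_z\Psi$ is a compact perturbation of $h\mapsto(\Delta h,h|_{\bigcup O_i})$. By the interior elliptic estimate, it has finite-dimensional kernel and closed range. Let $\pi_0$ and $\pi_1$ be the orthogonal projections onto these. The implicit function theorem solves
\[
\pi_1\Psi(z,\eta,L)=0,\qquad\pi_0z=\xi
\]
for $z=z(\xi,\eta,L)$, analytically in $(\xi,\eta,\D(L_i))$. Then
\[
F(\xi,\eta,L)=E\big(W(z(\xi,\eta,L),\eta,L)\big)
\]
is a basic function, by Proposition \ref{prop:dulac}. Here any $L_i$ with a finite limit is counted among the bounded variables.

Take $\xi=\pi_0z_w$ and $z=z(\xi,\eta,L)$. Then $\|z-z_w\|\le C\delta$ and $\|\Psi(z,\eta,L)\|\le C\delta$. So the corresponding map $W$ satisfies $\|W-w\|_{H^5(K)}\le C\delta$, and \eqref{close} holds with $W$ in place of $U$. Its tension is supported in $K$, and $\|\T(W)\|_{L^2}\le C\delta$.

\vspace{1mm}
\noindent\emph{Step 3. Energy and gradient.} Expand the energy to second order along the segment from $w$ to $W$. Using (i), (ii) and \eqref{close}, we get
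\[
|E(w)-F(\xi,\eta,L)|\le C\delta^2\Big(1+\sum L_i^3\Big)\le C\delta^{3/2}.
\]
For any variation of $(\xi,\eta,L)$, the boundary terms on $\p K$ from $K$ and from the necks cancel. This leaves
\[
\dot F=-\int_K\langle\T(W),\dot W\rangle+\p_\eta E_{g_\eta}(W,K)\,\dot\eta-\frac12\sum_iH(W,L_i/2)\,\dot L_i .
\]
The bound on $\D'$ gives
\[
\|\dot W\|_{L^2(K)}\le C\Big(|\dot\xi|+|\dot\eta|+\sum e^{-L_i/30}|\dot L_i|\Big).
\]
By (ii), $|\p_\eta E_{g_\eta}(W,K)|\le C\delta$. By (iii), (iv) and \eqref{close}, $|H(W,L_i/2)|\le C\delta e^{-L_i/8}$. Therefore
\[
|\p_\xi F|+|\p_\eta F|+\sum e^{L_i/30}|\p_{L_i}F|\le C\delta .
\]
Apply Theorem \ref{thm:finite}, with $E_*$ the value of $F$ at the limit point.
\end{proof}

\section{Bubble-tree estimates}\label{sec:tree}

We return to the settings (S) and (T) of \S\ref{ss:slices}. Fix $\eps>0$, small in terms of $N$. Constants $C_N$ depend only on $N$. Other constants may also depend on $E_0$ and on the parameter $A$ below, and $\delta$ is small in terms of all of these. In case (T), all disks are taken inside $D_4$.

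\subsection{Good slices}
As in \cite{Lin,LR}, we begin by selecting slices with a maximal function. We say that $t_0\in(-3,3)$ is \emph{$A$-regular} if $v$ is smooth near $\{t_0\}\times\bar\Sigma$ and
\[
\int_{|t-t_0|<\tau}k\,dt\le A\tau\delta^2\qquad\text{for all }\tau\le1.
\]
By \eqref{basic}, the maximal inequality and Theorem \ref{thm:epsreg}, this fails on a set of measure at most $C(N,E_0)/A$. For an $A$-regular slice $w=v(t_0)$, we have $k(t_0)\le A\delta^2$ and $E(w)=\m+O(\delta^2)$. Write
\[
h(a,\rho)^2=\rho^{-2}\int_{D_{4\rho}(a)}\dist(y,a)^2|\nabla w|^2 .
\]

\begin{lemma}\label{lemma:regular}
Let $t_0$ be $A$-regular and $\rho\le\frac12$.

\vspace{1mm}
\noindent (a) If $0\le\chi\le1$ and $|\nabla\chi|\le C/\rho$, then $|m_\chi(t)-m_\chi(t_0)|\le C\delta|t-t_0|/\rho$ for $|t-t_0|\le1$.

\vspace{1mm}
\noindent (b) Suppose that $E(w,D_\rho(a))\le\eps$. Then $v$ is smooth, with $\rho^j|d^jv|\le C_{N,j}\sqrt\eps$, on
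\[
\{|t-t_0|\le\min(\tfrac12,\delta^{-1/4}\rho)\}\times D_{\rho/2}(a).
\]
On $\{|t-t_0|\le\rho\}\times D_{\rho/4}(a)$, we have $\rho^{j+1}|d^jv_t|\le C_j\delta$. In particular $\rho^{j+2}|\nabla^j\T(w)|\le C_j\delta$ on $D_{\rho/4}(a)$.

\vspace{1mm}
\noindent (c) We have
\[
\rho^{-3}\int_{|t-t_0|<\rho}\int_{D_{2\rho}(a)}\dist(y,a)^2|dv|^2\le C\left(h(a,\rho)^2+\delta^2\right).
\]

\noindent (d) Let $X$ be a vector field supported in $D_{2\rho}(a)$, with $|\nabla X|\le C$. Suppose that $E(w,D_{\rho/20}(y))\le\eps$ at every point $y$ where $X$ is not conformal. Then $\big|\int S\cdot\nabla X\big|\le C\delta$ at $t=t_0$. If also $X(a)=0$, then
\[
\Big|\int S\cdot\nabla X\Big|\le C\delta\left(h(a,\rho)+\delta\right).
\]
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{cons}, \eqref{basic} and Cauchy--Schwarz.

For (b), take $\chi$ supported in $D_\rho(a)$ and equal to $1$ on $D_{3\rho/4}(a)$. By (a), $m_\chi\le2\eps$ on the stated range of times and slightly beyond it. The integral of $k$ over this range is at most $C\delta^{7/4}\rho$. So Theorem \ref{thm:epsreg} applies on balls of radius comparable to $\rho$. The equation is invariant under translation in $t$, so $v_t$ solves its linearization. Interior estimates give
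\begin{equation}\label{jacobi}
\rho^{2j+2}|d^jv_t|^2\le C_j\,\rho^{-1}\int_{B_{c\rho}}|v_t|^2
\end{equation}
at the center of each such ball. The remaining claims follow from regularity of $t_0$ and \eqref{slicetension}.

For (c), let $\phi$ be $\dist(\cdot,a)$ times a cutoff supported in $D_{4\rho}(a)$. We have $\int\phi^2|\nabla v|^2\le2|m_{\phi^2}|+C\rho^2k$, so \eqref{cons} gives
\[
|m_{\phi^2}'|\le C\rho k+C\rho^{-1}|m_{\phi^2}| .
\]
By Gronwall's inequality, $|m_{\phi^2}|\le C\rho^2(h^2+\delta^2)$ for $|t-t_0|\le\rho$. This proves (c).

For (d), average \eqref{stress} against a bump function in $t$ of width $\rho/20$. The right side is at most $C\delta^2$, plus $C\delta/\rho$ times the root mean square in $t$ of $\|\nabla_Xv\|_{L^2}$. The latter is at most $C\rho$ in general, and at most $C\rho(h+\delta)$ by (c) when $X(a)=0$. Since $S$ is trace-free, the integrand on the left is supported where $X$ is not conformal. There $|\nabla v(t)-\nabla w|\le C\delta/\rho$ by (b). So the average differs from the value at $t_0$ by at most $C\delta(\|\nabla w\|_{L^2}+\delta)$, with the norm taken over that region. This gives the first estimate. It gives the second as well, because $\rho|\nabla w|\le C(h+\delta)$ on that region, by (b) and the interior estimate for $\Delta w=\T(w)-\Gamma(\nabla w,\nabla w)$. (If the region comes close to $a$, bound $w$ on a small disk about $a$ by its values on a surrounding annulus.)
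\end{proof}

We will use the following covering statement, both for geodesic disks and for Euclidean disks in a chart.

\begin{lemma}\label{lemma:centers}
Let $w$ be smooth, and let $r(y)$ be the largest $r\le1$ with $E(w,D_r(y))\le\eps$. There are at most $E(w)/\eps$ points $a_i$, with $\lambda_i=r(a_i)<1$, such that
\[
3r(y)\ge\min\Big\{1,\ \min_i\big(\dist(y,a_i)+\lambda_i\big)\Big\}.
\]
\end{lemma}
\begin{proof}
Among the disks $D_{r(y)}(y)$ with $r(y)<1$, repeatedly choose one of least radius that is disjoint from those already chosen. Each has energy $\eps$. Every disk in the family meets a chosen disk of no larger radius.
\end{proof}

Fix an integer $n_0\ge5(E_0+1)/\eps+5$. An annulus $\{\rho_1\le\dist(y,a)\le\rho_2\}$ in a slice is \emph{admissible} if $\delta^{n_0}\le\rho_1<\rho_2\le\frac1{100}$, if $E(w,D_{\rho_1}(a))\ge\eps$, and if $r(y)\ge\dist(y,a)/20$ on it. We call an $A$-regular time \emph{$A$-good} if
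\begin{equation}\label{flux}
\Big|\int_{\mathcal U}v_{tt}\Big|\le A\delta\qquad\text{for every admissible annulus }\mathcal U .
\end{equation}
Lemma \ref{lemma:regular}$b$ alone gives \eqref{flux} with an extra factor $\log(1/\delta)$. The next lemma removes it.

\begin{lemma}\label{lemma:good}
For each $\gamma>0$ there exists $A$ such that, for small $\delta$, the times in $(-3,3)$ that are not $A$-good have measure less than $\gamma$.
\end{lemma}
\begin{proof}
Choose $A_1$ so that the set $Z$ of $A_1$-regular times omits measure less than $\gamma/2$. Constants in this proof may depend on $A_1$. Put $R=\delta^{-1/8}$. An admissible annulus is a union of at most $8n_0+1$ admissible annuli with
\[
\tau/R\le\rho_1<\rho_2\le\tau,\qquad\tau=R^{-j}/100,\quad0\le j\le8n_0 .
\]
So it suffices to treat one such $\tau$.

Divide $(-3,3)$ into intervals $I$ with lengths between $\tau/2$ and $\tau$. For each $I$ that meets $Z$, choose $t_I\in I\cap Z$. Apply Lemma \ref{lemma:centers} to $v(t_I)$ with $\eps/3$ in place of $\eps$, and let $b$ be one of the boundedly many resulting points. Let $\chi_l$ be a dyadic partition of unity about $b$, with $\chi_l$ supported where $2^{-l-1}\le\dist(y,b)\le2^{-l+1}$. Put $\mathcal U_l=\{2^{-l-2}\le\dist(y,b)\le2^{-l+2}\}$. Let $J$ be the set of $l$ such that $\tau/R\le2^{-l}\le\tau$, and $v$ is smooth with $|dv|\le2^l$ on $5I\times\mathcal U_l$.

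Let $\psi$ be a cutoff supported in $2I$ and equal to $1$ on $I$. For $l\in J$, put
\[
g_l(t)=\psi(t)\int_\Sigma\chi_lv_t,\qquad d_l^2=\int_{5I\times\mathcal U_l}|v_t|^2 .
\]
Then $\sum d_l^2\le C\int_{5I}k$. By \eqref{jacobi},
\[
\|g_l^{(i)}\|_{L^2(\R)}\le C2^{l(i-1)}d_l\qquad(i=0,1,2).
\]
Integrating by parts gives $|\langle g_l',g_{l'}'\rangle|\le C2^{-|l-l'|}d_ld_{l'}$. Hence $G=\sum_{l\in J}g_l'$ satisfies $\|G\|_2^2\le C\sum d_l^2$.

Let $G_q$ be the partial sum over $l\le q$, and let $\phi_q$ be a mollifier at scale $2^{-q}$. Then
\[
G_q-G*\phi_q=\sum_{l\le q}(g_l'-g_l'*\phi_q)-\sum_{l>q}g_l*\phi_q'
\]
has $L^2$ norm at most $C\sum_l2^{-|l-q|}d_l$. Summing the squares over $q$, and applying the maximal inequality to $G*\phi_q$, we obtain
\[
\int_I\sup_q|G_q|^2\,dt\le C\int_{5I}k\,dt .
\]
Now sum over $b$ and $I$ and use \eqref{basic}. Outside a set of times of measure $C/A_2^2$, all these partial sums are at most $A_2\delta$.

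Let $t\in I\cap Z$ lie outside this set, and consider an admissible annulus at time $t$ in the given range. By Lemma \ref{lemma:regular}$a$, the disk $D_{2\rho_1}(a)$ has energy at least $\eps/2$ at time $t_I$. So one of the points $b$ lies within $6\rho_1$ of $a$. By Lemma \ref{lemma:regular}$b$, all $l$ with $100\rho_1\le2^{-l}\le\rho_2/100$ belong to $J$. Together they contribute at most $2A_2\delta$ to the integral in \eqref{flux}. The rest of the annulus occupies boundedly many dyadic scales, and contributes $O(\delta)$ by the same lemma. Choose $A_2$, and then $A$, sufficiently large.
\end{proof}

\subsection{Decay along necks}
Fix an $A$-good slice $w$. In case (S), some disk of radius $c(E_0,\eps)$ has energy less than $\eps$. Project stereographically from its center. In case (T), interpolate $w$ to a constant in $3<|y|<4$ and extend it over $\C\cup\{\infty\}$. By \eqref{offaxis}, this creates tension $O(\delta)$ and changes the energy by $O(\delta^2)$.

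In both cases we now use Euclidean disks in $\C$ to define $r(y)$, $a_i$ and $\lambda_i$. The $a_i$ lie in a fixed compact set. Small Euclidean disks are uniformly comparable to geodesic disks, so Lemma \ref{lemma:regular} remains available.

\begin{lemma}\label{lemma:decay}
Let $a$ be one of the $a_i$, let $\rho\le10^{-3}$, and put $s=\log(\rho/|y-a|)$. Suppose that $r(y)\ge|y-a|/6$ for $-3\le s\le L+3$. Using the cylindrical metric, let $\alpha=\sup_{-3\le s\le1}|\nabla w|$, so that $\alpha\le C_N\sqrt\eps$. Then for $0\le s\le L$ and $1\le j\le6$,
\begin{gather}
|\nabla^jw|\le C_N\left(\alpha e^{-s/2}+\sqrt\eps\,e^{(s-L)/2}\right)+C\delta,\label{decay}\\
h(a,\rho e^{-s})\le C(e^{-s^*/2}+\delta),\qquad|H(w,s)|\le C\delta(e^{-s^*/2}+\delta).\label{decayH}
\end{gather}
\end{lemma}
\begin{proof}
As in \cite{QT}, we estimate the angular part directly and recover the radial part from $H$. By Lemma \ref{lemma:regular}$b$, we have $|\nabla w|\le C_N\sqrt\eps$, and $\T(w)$ is $O(\delta)$ together with its derivatives. Put
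\[
\phi(s)=\sup_{\{s\}\times S^1}|\nabla w|,\qquad\phi_*(s)=\sup_{-3\le s'\le L+3}e^{-\frac34|s-s'|}\phi(s').
\]
Cut off $w-\bar w$ near the ends, and use the decay of the Green kernel on mean-free functions. This gives
\[
|\nabla(w-\bar w)|\le C_N\left(\alpha e^{-s}+\sqrt\eps\,e^{s-L}+\sqrt\eps\,\phi_*(s)\right)+C\delta .
\]

Directly from its definition, $h(a,\rho e^{-s})\le C(\phi_*(s)+e^{s-L})$. Apply Lemma \ref{lemma:regular}$d$ to a radial cutoff of the field $y-a$. This bounds an average of $H$ over an interval of bounded length. Since $\p_sH=2\int\T(w)\cdot w_s=O(\delta\phi)$, we obtain
\[
|H(w,s)|\le C\delta\left(\phi_*(s)+e^{s-L}+\delta\right).
\]
By Young's inequality, $|H|^{1/2}\le\sqrt\eps\,(\phi_*+e^{s-L})+C\delta$. Also $2\pi|\bar w'|^2\le\int|w_\theta|^2d\theta+H$. Therefore
\[
\phi(s)\le C_N\left(\alpha e^{-s}+\sqrt\eps\,e^{s-L}+\sqrt\eps\,\phi_*(s)\right)+C'\delta .
\]

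Let $Q$ be the supremum on $[0,L]$ of $\phi/(\alpha e^{-s/2}+\sqrt\eps\,e^{(s-L)/2}+C'\delta)$. The last inequality gives $Q\le C_N(1+\sqrt\eps\,Q)$, so $Q\le C_N$. This proves \eqref{decayH}, and \eqref{decay} for $j=1$. Interior estimates give the higher derivatives.
\end{proof}

\subsection{Decomposition of a slice}

\begin{thm}\label{thm:slice}
Given $E_0$ and $A$, there exist a finite set $\EE$, a Dini modulus $\omega$ and a constant $C$ as follows. For small $\delta$, each $A$-good slice $w$ determines at most $(E_0+1)/\eps$ $C\delta$-tubes for $u$, whose masses $\m_i$ satisfy
\[
\sum\m_i\le\m+C\delta^2,\qquad\dist\Big(\m-\sum\m_i,\ \EE\Big)\le\omega(\delta).
\]
In case (T), one of the following holds.
\begin{itemize}
\item[(a)] Every $\m_i$ is at most $\m-\eps/2$. We then say that the slice \emph{splits}.
\item[(b)] There is a point $a$ such that $|y-a|\,|\nabla w|\le C\delta$ wherever $|y-a|\ge\delta^2$.
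\end{itemize}
\end{thm}
\begin{proof}
\emph{Step 1. The tree.} Put $Q=10^3$. We proceed recursively, starting with the scale $\rho=1$ and the set of all indices $i$. Given a scale $\rho$ and a set of indices, the pigeonhole principle provides $\rho'\le\rho/Q^2$, with $\rho'/\rho$ in a fixed finite set, such that none of the numbers $\lambda_i$ and $|a_i-a_j|$ lies in
\[
\left[e^{-10}\rho'/(2Q),\ Q\rho'\right].
\]
The indices with $\lambda_i<\rho'$ fall into classes under the relation $|a_i-a_j|<\rho'$. In each class choose a center $a$, and put $\rho''=Q\max_j(|a_j-a|+\lambda_j)$, the maximum being over the class. Call $\{\rho''\le|y-a|\le\rho'\}$ a \emph{neck}, and repeat the construction with this class and the scale $\rho''$.

At the next step the class either divides or loses an index. So the depth of the recursion is at most the number of indices. Each neck has length at least $10$, and satisfies the hypothesis of Lemma \ref{lemma:decay}, by Lemma \ref{lemma:centers}. On the complementary component of scale $\rho$, together with its collars, we have $r(y)\ge c\rho$.

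\vspace{1mm}
\noindent\emph{Step 2. Cutting.} Call a neck \emph{long} if its length exceeds $4\log(1/\delta)$. On each branch, cut the first long neck at $s=2\log(1/\delta)$, that is, at the radius $\rho_*=\delta^2\rho'$. Within a bounded distance of the cut, Lemma \ref{lemma:decay} gives
\begin{equation}\label{cut}
|\nabla^jw|\le C\delta,\qquad h\le C\delta .
\end{equation}
Interpolate $w$ to a constant over the next unit of length, and close up with a disk of fixed size. Call the resulting map $\hat w$. Then
\begin{equation}\label{bookkeeping}
\m=E(\hat w)+\sum_{\text{cuts}}E(w,D_{\rho_*}(a))+O(\delta^2).
\end{equation}

\vspace{1mm}
\noindent\emph{Step 3. Above the cuts.} After rescaling, each retained complementary component is a sphere or disk with well-separated round holes. The radii of the holes lie in a finite set, and their centers lie in a compact set. Near a given configuration of centers, pull back by the maps $y\mapsto y+\sum\eta_i\chi_i(y)$, where $\chi_i$ is a cutoff equal to $1$ near the $i$th hole. Multiply the pulled-back metric by a fixed function that makes it cylindrical on the collars and smooth at infinity. This defines a frame. By compactness, the domain of $\hat w$ is conformal to some $\Sigma_{\eta,L}$ for one of finitely many frames.

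We check the hypotheses of Theorem \ref{thm:preloj}.
\begin{itemize}
\item Condition (i) holds by construction.
\item The first two parts of (ii) follow from Lemma \ref{lemma:regular}$b$ and \eqref{cut}. Each component of $\p_\eta E$ has the form $\pm\int S\cdot\nabla X$, where $X$ is a cutoff of a translation and is constant on a hole. So the third part follows from Lemma \ref{lemma:regular}$d$.
\item Condition (iii) follows from \eqref{decay} for small $\eps$, since $\delta\le\delta^{1/2}e^{-L_i/8}$.
\item The first part of (iv) follows from \eqref{decayH}. For the second, note that $\int\T(w)$ is conformally invariant. By \eqref{slicetension}, it equals $-\int v_{tt}+O(\delta)$. All retained scales exceed $\delta^{n_0}$, so each subannulus of a neck agrees with an admissible annulus up to boundedly many dyadic scales. Now use \eqref{flux} and Lemma \ref{lemma:regular}$b$.
\end{itemize}
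Hence $\dist(E(\hat w),\EE)\le\omega(\delta)$ for suitable $\EE$ and $\omega$.

\vspace{1mm}
\noindent\emph{Step 4. Below the cuts.} For each cut, let $p\in\R^3$ be the point corresponding to $(t_0,a)$, and let $\ell$ be the line through $p$ normal to the slice. By Lemma \ref{lemma:regular}$c$ and \eqref{cut}, $(p,c\rho_*,\ell)$ is a $C\delta$-tube for a fixed small $c$.

Let $\chi$ be a cutoff of $D_{\rho_*}(a)$. For $|t-t_0|\le\rho_*$, we have $|dv|\le C\delta/\rho_*$ on the support of $\nabla\chi$, by \eqref{cut} and Lemma \ref{lemma:regular}$b$. So \eqref{cons} gives $m_\chi(t)=E(w,D_{\rho_*}(a))+O(\delta^2)$ at these times. Moreover, $|x-p|^2$ differs by $O(\dist(x,\ell)^2)$ from the squared distance between $x$ and the slice. As in \eqref{mass}, we conclude that
\[
\m(p,c\rho_*)=E(w,D_{\rho_*}(a))+O(\delta^2).
\]
Together with \eqref{bookkeeping}, this proves the first assertion.

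Finally, suppose in case (T) that some $\m_i>\m-\eps/2$. The energy of $w$ outside the corresponding disk $D_{\rho_*}(a)$ is then less than $\eps$. So Lemma \ref{lemma:decay} applies to the whole annulus $\{\rho''\le|y-a|\le10^{-3}\}$, where $\rho''\le\delta^4$. By \eqref{offaxis}, we have $|a|\le10^{-5}$ for small $\delta$, and hence $\alpha\le C\delta$. Now \eqref{decay} and \eqref{offaxis} give (b).
\end{proof}

\section{Main theorems}\label{sec:main}

\subsection{Splitting or decay}
The following dichotomy has the form of an excess decay lemma in the style of Allard \cite{All}.

\begin{thm}\label{thm:dichotomy}
Given $E_0$, there exist $A,C,\theta,\delta_0>0$ as follows. Let $(0,1,\ell)$ be a $\delta$-tube with $\delta\le\delta_0$ and $\eps/2\le\m\le E_0$. There is a line $\ell'$, within $C\delta$ of $\ell$ in position and direction, such that one of the following holds.
\begin{itemize}
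\item[(a)] Some $C\delta$-tube along $\ell'$, of mass $\m+O(\delta^2)$, has an $A$-good slice that splits.
\item[(b)] For every $p\in\ell'$ with $|p|\le\frac15$, the triple $(p,\theta,\ell')$ is a $\delta/2$-tube of mass $\m+O(\delta^2)$.
\end{itemize}
\end{thm}
\begin{proof}
The assertions about masses follow from \eqref{mass}.

\vspace{1mm}
\noindent\emph{Step 1. Centering.} Let $P(t)=m_{\chi_0y}(t)\in\R^2$ be the first moment. By \eqref{virial} and \eqref{offaxis}, $P''=O(\delta^2)$. By Cauchy--Schwarz, $\int|P|\,dt=O(\delta)$. Thus
\[
P(t)=\m\,l(t)+O(\delta^2)
\]
for an affine function $l=O(\delta)$. Let $\ell'$ be the graph of $l$, and let $p'=(0,l(0))$. Then $(p',\frac14,\ell')$ is a $C_1\delta$-tube.

Euclidean coordinates adapted to $\ell'$ satisfy $y'=y-l(t)+O(\delta^2)$ and $t'=t+O(\delta)$. Also $\int|y'||du|^2=O(\delta)$ on the new tube. So for a fixed test function $\psi$, the integral of the new first moment against $\psi$ equals
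\[
\int\psi\,(P-l\,m_{\chi_0})\,dt+O(\delta^2)=O(\delta^2).
\]
The new first moment is also affine up to $O(\delta^2)$, so it is itself $O(\delta^2)$.

Rescale the new tube and rename its parameter $\delta$. It now suffices to prove the following. Let $u_j$ be $\delta_j$-tubes along the $t$-axis, with $\delta_j\to0$, masses bounded above and below, and $|P|\le C\delta_j^2$. Suppose that for each $A$, no $A$-good slice of $u_j$ splits once $j$ is large. Then, along a subsequence,
\begin{equation}\label{goal}
\limsup_{j\to\infty}\ \sup_{|t|\le1}\ \delta_j^{-2}\theta^{-3}\int_{B_{10\theta}(t,0)}|y|^2|du_j|^2\le C_2\theta^2\qquad\text{for }\theta\le\tfrac1{100},
\end{equation}
with $C_2$ absolute. Indeed, choosing $\theta$ with $C_2\theta^2<(2C_1)^{-2}$ then proves the theorem by contradiction.

\vspace{1mm}
\noindent\emph{Step 2. The second moment does not concentrate.} On an $A$-good slice, Theorem \ref{thm:slice}$b$ gives $\int|y-a||du_j|^2\le C_A\delta_j^2$. Since $P=O(\delta_j^2)$ and the mass is bounded below, we get $|a|\le C_A\delta_j^2$. Therefore
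\[
\int_{D_\rho}|y|^2|du_j|^2\le C_A(\rho^2\delta_j^2+\delta_j^4)\qquad\text{on $A$-good slices.}
\]

To treat the other slices, note from \eqref{virial} that $m_{\chi_0|y|^2}$ and its second derivative are $O(\delta_j^2)$ in $L^1$. So this function is $O(\delta_j^2)$ uniformly. Using \eqref{offaxis} for $|y|\ge\gamma$, we obtain for each $\gamma>0$
\[
\int_{D_1}|y|^2|du_j|^2\le C_\gamma\delta_j^2+2\gamma^2k(t).
\]
By Lemma \ref{lemma:good}, the slices that are not $A$-good have arbitrarily small measure when $A$ is large. Choosing $\gamma$, then $A$, then $\rho$, we conclude that
\begin{equation}\label{noconc}
\lim_{\rho\to0}\limsup_{j\to\infty}\ \delta_j^{-2}\int_{-3}^3\int_{D_\rho}|y|^2|du_j|^2=0 .
\end{equation}

\vspace{1mm}
\noindent\emph{Step 3. The blow-up is smooth.} By \eqref{offaxis}, after subtracting constants, a subsequence of $u_j/\delta_j$ converges smoothly away from the axis to a harmonic function $V$. On $(-3,3)\times D_5$,
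\[
\int|y|^2|dV|^2\le1,\qquad\int|V_t|^2<\infty .
\]
By the Hardy and Poincar\'e inequalities, $V$ minus a constant has $L^2$ norm bounded by an absolute constant.

Let $\bar V$ be the average of $V$ over rotations about the axis. A test function with zero angular average is $O(|y|)$. Multiplying it by a logarithmic cutoff at the axis changes its Laplacian by an arbitrarily small amount in $L^2$. Hence $V-\bar V$ is harmonic across the axis.

It remains to exclude a line source in $\bar V$. Write $r=|y|$, let $\vartheta$ be the polar angle, and put $\mathcal U_\rho=\{\rho<r<2\rho\}$. Let $\zeta$ equal $1$ on $[0,1]$, equal $0$ on $[2,\infty)$, and be linear in between. Apply \eqref{virial} to
\[
\chi=\chi_0\int_0^{r}r'\zeta(r'/\rho)\,dr'.
\]
On $D_\rho$ the stress term vanishes, because $S$ is trace-free, and the other term is nonnegative. We obtain
\[
m_\chi''\ge\frac12\int_{\mathcal U_\rho}\frac r\rho\left(|\p_ru_j|^2-r^{-2}|\p_\vartheta u_j|^2-|\p_tu_j|^2\right)-C\rho^2\delta_j^2 .
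\]
Integrate against $0\le\psi\in C^\infty_c(-3,3)$, divide by $\delta_j^2$, and let $j\to\infty$ using \eqref{noconc}. This gives
\[
\int\psi\int_{\mathcal U_\rho}|V_r|^2\le C\int\psi\int_{\mathcal U_\rho}\left(r^{-2}|V_\vartheta|^2+|V_t|^2\right)+C\int\min(r^2,\rho^2)|dV|^2+C\rho^2 .
\]
Every term on the right tends to zero with $\rho$. So the flux of $\bar V$ through thin cylinders about the axis tends to zero as a distribution in $t$.

Now use a rotation-invariant test function, whose radial derivative is $O(r)$, and cut it off in $\mathcal U_\rho$. The errors are bounded by $C(\|V_r\|_{L^2}+\|V\|_{L^2})$ over $\mathcal U_\rho$ and the support in $t$, and these tend to zero. Hence $\bar V$ is harmonic across the axis as well.

Thus $V$ is harmonic, and $|dV|$ is bounded by an absolute constant on $(-2,2)\times D_1$. Together with \eqref{noconc}, this proves \eqref{goal}.
\end{proof}

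\subsection{Proof of Theorems \ref{thm:loj} and \ref{thm:tube}}
We prove Theorem \ref{thm:tube} by induction on the bound for the mass, in steps of $\eps/4$.

Suppose first that $\m\le\eps$. By \eqref{mass} and Theorem \ref{thm:epsreg}, $|du|^2\le C(\m+\delta^2)$ on $B_1$. Splitting the integral that defines $\m$ at $|y|=\rho$ gives
\[
\m\le C\rho^2(\m+\delta^2)+C\rho^{-2}\delta^2 .
\]
For a fixed small $\rho$ this yields $\m\le C\delta^2$, and we may take $\EE=\{0\}$.

Now let $\m>\eps$. By Theorem \ref{thm:epsreg}, there is a plane $\mathcal P=\{t=t_1\}$, with $|t_1|<\frac1{10}$, that contains no singular point of $u$. Apply Theorem \ref{thm:dichotomy} repeatedly for as long as alternative (b) holds, each time centering the new tube at $\ell'\cap\mathcal P$. This is possible because the total change in direction is $O(\delta)$, and each center after the first lies on $\mathcal P$. After $q$ steps we have a $2^{-q}\delta$-tube of radius $\theta^q$. Its mass is $\m+O(\delta^2)$ uniformly in $q$, since the errors form a geometric series.

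The process must stop. Otherwise the centers would converge to a point of $\mathcal P$, near which $u$ is smooth, and the masses would tend to zero. So alternative (a) occurs for a tube of mass $\m+O(\delta^2)$, with parameter at most $C\delta$. By Theorem \ref{thm:slice}, there are boundedly many $C\delta$-tubes with
\[
\m_i\le\m-\eps/4,\qquad\dist\Big(\m-\sum\m_i,\ \EE\Big)\le\omega(C\delta)+C\delta^2 .
\]
The induction hypothesis applies to each $\m_i$. Sums of boundedly many elements of a finite set form a finite set, so the induction step is complete. This proves Theorem \ref{thm:tube}.

For Theorem \ref{thm:loj}, choose a good slice in case (S) by Lemma \ref{lemma:good}. Apply Theorem \ref{thm:slice} to it, and Theorem \ref{thm:tube} to each of the resulting tubes. \qed

\subsection{Proof of Theorem \ref{thm:unique} and Corollary \ref{cor:unique}}
We may take $x_0=0$ and $R=1$. Put
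\[
\Theta_j=\Theta(0,e^{-8j}),\qquad\delta_j^2=\Theta_j-\Theta_{j+1}.
\]
By Theorem \ref{thm:loj}, $\dist(\Theta_j,\EE)\le\omega(\delta_j)$.

Consider the indices $j$ with $2^{-q-1}<\delta_j\le2^{-q}$. The corresponding intervals $(\Theta_{j+1},\Theta_j)$ are disjoint, have length at least $4^{-q-1}$, and lie within $\omega(2^{-q})+4^{-q}$ of the finite set $\EE$. So there are at most $C(4^q\omega(2^{-q})+1)$ such indices. The indices with $\delta_j>1$ contribute at most $E_0$ to $\sum\delta_j$. Therefore
\[
\sum_j\delta_j\le E_0+C\sum_{q\ge0}\left(2^q\omega(2^{-q})+2^{-q}\right)\le C(N,E_0),
\]
by the Dini condition.

Let $v(t,y)=u(e^{-t}y)$ for $t>0$. Since $\int_{8j}^{8j+8}k\,dt=\delta_j^2$, we obtain
\[
\int_0^\infty\|v_t\|_{L^2(S^2)}\,dt\le\sqrt8\sum_j\delta_j\le C(N,E_0).
\]
This is part (b). It shows that $v(t)$ converges in $L^2(S^2)$ to a map $\phi$, and hence that $u_r\to\phi(x/|x|)$ in $L^2_{loc}$.

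For each Lipschitz function $\chi$ on $S^2$, \eqref{cons} gives $|m_\chi'|\le C_\chi(k+\sqrt k)$, which is integrable. So $m_\chi(t)$ has a limit $\mu(\chi)$. Because $\int k<\infty$, these limits define a nonnegative measure $\mu$ on $S^2$. In polar coordinates $(\rho,y)$, we then have
\[
\tfrac12|du_r|^2dx\rightharpoonup d\rho\otimes\mu\qquad\text{as }r\to0 .
\]
Only finitely many points of $S^2$ carry $\mu$-mass above a fixed small threshold. Away from the corresponding rays and the origin, Theorem \ref{thm:epsreg} gives smooth convergence. So $\phi$ is harmonic away from finitely many points, and it extends smoothly over them by \cite{SU}. By lower semicontinuity, $\mu-\frac12|\nabla\phi|^2dy$ is a nonnegative measure, and it is supported at these points. This proves part (a).

Letting $j\to\infty$ in $\dist(\Theta_j,\EE)\le\omega(\delta_j)$ shows that every density less than $E_0$ belongs to $\EE$. This is Corollary \ref{cor:unique}$a$. For Corollary \ref{cor:unique}$b$, the bound in Theorem \ref{thm:unique}$b$ is independent of $R$. So $\int_{-\infty}^\infty\|v_t\|_{L^2}\,dt<\infty$, and the same argument applies as $t\to-\infty$. \qed

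\end{document}
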